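\documentclass{amsart}
\usepackage[svgnames]{xcolor}
\usepackage{amssymb,mathtools,tikz-cd,enumitem}
\usepackage[colorlinks=true,citecolor=ForestGreen,linkcolor=MediumOrchid]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\mydef}[1]{\emph{\color{DarkOrchid}#1}}
\newcommand{\op}{\textup{op}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
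\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sm}{\mathcal{M}}
\newcommand{\dm}{\overline{\mathcal{M}}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Mtil}{\widetilde{M}}
\newcommand{\bord}{\mathsf{Bord}}
\newcommand{\cob}{\mathsf{Cob}}
\newcommand{\csp}{\mathsf{Csp}}
\newcommand{\mt}[1]{\tau_{\geq 0}MTSO(#1)}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\subjclass[2020]{18M85, 18N70, 14H10, 57R56}
\keywords{modular operad, cyclic operad, cohomological field theory}

\begin{document}

\title{Semisimple cohomological field theories over ring spectra}
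\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the semisimple algebras over the modular $\infty$-operad of stable curves, with values in any stable presentably symmetric monoidal $\infty$-category.
This is a homotopy coherent Givental--Teleman theorem, valid over every commutative ring spectrum.
We also classify the semisimple algebras over the cyclic $\infty$-operad of genus zero curves.
Each of these determines an invertible three-dimensional field theory, whose trivializations are exactly the extensions of the algebra to all genera.
The resulting obstruction vanishes for even rational coefficients, but not over the sphere spectrum or real $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

Getzler and Kapranov defined modular operads to record how the moduli spaces $\Mbar_{g,n}$ of stable curves are glued to one another \cite{GK}; the curves of genus zero form a cyclic operad.
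Algebras over the homology of this modular operad are the cohomological field theories (CohFTs) of Kontsevich and Manin \cite{KM}, which axiomatize Gromov--Witten invariants.
The main structural result about them was conjectured by Givental \cite{Givental} and proved by Teleman \cite{Teleman}: over $\mathbb{C}$ the semisimple theories can be listed, and they are determined by their genus zero parts up to Hodge classes.

Cyclic operads now have a settled homotopy theory, thanks to the comparison of models by Doherty and Hackney \cite{DH}.
Two of the directions they leave open are the passage to modular operads and the study of algebras.
Here we study the algebras over the motivating example, in both its cyclic and its modular form, and determine all of the semisimple ones.

Let $\cV$ be a stable presentably symmetric monoidal $\infty$-category, such as the modules over a commutative ring spectrum.
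A \mydef{homotopy CohFT} in $\cV$ is an object $V$ with a perfect symmetric copairing $\one \to V \otimes V$, together with maps
\[
  \Mbar_{g,n} \longrightarrow \Map(V^{\otimes n}, \one) \qquad (n \geq 1,\ 2g-2+n>0)
\]
which are coherently compatible with permutations and gluing.
It is \mydef{semisimple} if the coproduct followed by the product is an equivalence $V \to V$.

The classification has three ingredients.
The first is a \emph{finite \'etale} (that is, separable and dualizable) commutative algebra $A$ in $\cV$; its multiplication has a unique bimodule section $\Delta$.
The second is the Madsen--Tillmann spectrum, along with the map
\[
  s \colon \Sigma^\infty_+ BSO(3) \longrightarrow \mt{2}
\]
given by the universal sphere bundle.
For the third, let $\sigma \colon BSO(3) \to GL_1A$ be a map.
We write $A_\sigma$ for the object $A$ with the trivial circle action and the $O(2)$-invariant copairing $\Delta \circ \sigma|_{BO(2)}$.
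A \emph{trivialization} of $A_\sigma$ is a way of descending this structure along $O(2) \to O(1)$; see Definition~\ref{def state}.

\begin{thmx}\label{intro classification}
The space of semisimple homotopy CohFTs in $\cV$ is equivalent to the space of triples $(A,\phi,R)$, where $A$ is a finite \'etale algebra in $\cV$, $\phi \colon \mt{2} \to gl_1A$ is a map of spectra, and $R$ is a trivialization of $A_{\phi s}$.
\end{thmx}

With two-periodic complex coefficients, $\phi$ becomes a Frobenius form together with a series in the $\kappa$-classes, and $R$ becomes Givental's $R$-matrix (Example~\ref{ex rational}).
These are the parameters found by Teleman.
Theorem~\ref{intro classification} applies equally to integral, mod $p$, and generalized cohomology, and it describes the whole moduli space.

\subsection*{Cyclic operads and reconstruction}
A \mydef{genus zero theory} is an algebra over the cyclic operad formed by the $\Mbar_{0,n}$.
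The reconstruction problem asks for its extensions to all genera.

\begin{thmx}\label{intro reconstruction}
The space of semisimple genus zero theories in $\cV$ is equivalent to the space of triples $(A,\sigma,R)$, where $A$ is finite \'etale, $\sigma \colon BSO(3) \to GL_1A$, and $R$ is a trivialization of $A_\sigma$.
Restriction to genus zero is $(A,\phi,R) \mapsto (A,\phi s,R)$.
The space of extensions of $(A,\sigma,R)$ to a homotopy CohFT is the space of null-homotopies of the composite
\[
  \mt{3} \longrightarrow \Sigma^\infty_+ BSO(3) \xrightarrow{\ \sigma\ } gl_1A.
\]
\end{thmx}

By \cite{GMTW}, this composite is an invertible oriented three-dimensional field theory with values in $A$-modules.
We call it the \mydef{anomaly}.
For even rational coefficients it vanishes, and its null-homotopies are parametrized in the degrees of the Hodge classes.
In general it does not vanish, so that \emph{semisimplicity does not guarantee the existence of a higher genus theory}.
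There is already a counterexample of rank one over the sphere spectrum or $KO$ (Example~\ref{ex anomaly}).

\subsection*{Two comparisons}
Write $\dm$ for the modular operad of stable curves, and $\sm$ for that of stable surfaces with parametrized boundary, in which the boundary circles may be rotated.
The first step of the proof removes the nodes.

\begin{thmx}\label{intro nodes}
The modular operad $\dm$ is obtained from $\sm$ by universally trivializing the circle action.
In particular, a homotopy CohFT is the same thing as an $\sm$-algebra with a trivialization of its state space.
The same holds in genus zero.
\end{thmx}

The second step replaces modular operads by a directed structure.
Doherty and Hackney control a cyclic operad through its underlying operad, using that a choice of leg orients a tree.
A leg does not orient a graph, but we show that the suitable orientations form a contractible space.
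For a modular operad $P$, let $\cob_+(P)$ be the category of $P$-labelled bordisms in which each component has an output.

\begin{thmx}\label{intro prop}
Let $P$ be a modular operad and $\cC$ a symmetric monoidal $\infty$-category.
Then $P$-algebras in $\cC$ are equivalent to symmetric monoidal functors $\cob_+(P) \to \cC$ whose copairing is perfect.
\end{thmx}

In $\cob_+(\sm)$ the handle can be inverted by a mapping telescope.
The Madsen--Weiss theorem identifies the result, as seen by stable targets, with a category of labelled cospans, and we classify the functors out of that category.

\subsection*{Related work and future directions}

\begin{enumerate}[label=\arabic*., left=0pt]
\item
The idea of using an invertible handle to reach the stable range is Teleman's \cite{Teleman}.
His theorem concerns cohomology classes in characteristic zero; we neither use nor reprove it.
Chain-level CohFTs in characteristic zero and their deformations are studied in \cite{DSVV}.
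Invertible theories on smooth surfaces are classified by \cite{GMTW}, and the rank one case of Theorem~\ref{intro reconstruction} should be compared with their genus filtration in \cite{Steinebrunner}.
\item
Theorem~\ref{intro nodes} is a form of a prediction of Kontsevich.
It is known for operads \cite{DrummondCole,KMS,OV}, for properads by work of Deshmukh \cite{Deshmukh}, which is the closest result, and on rational homology \cite{Tu}.
We give a short proof of the version we need.
The link between $R$-matrices and trivializations is also due to Kontsevich; see \cite{DSV}.
\item
Barkan and Steinebrunner are developing a general theory of modular $\infty$-operads \cite{Steinebrunner}, and our construction of bordism categories follows their ideas.
Labelled cospans appear in \cite{Tropical,BS}, and Kan extensions of field theories in \cite{BSZ}.
Lemma~\ref{lem modules} is a variant of Willwacher's description of cyclic operads through modules \cite{Willwacher}; see also \cite[Theorem 4.9]{Steinebrunner} and \cite{ACP}.
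\item
We impose no flat unit axiom, and our curves have at least one marked point.
We also use only the homotopy types of the moduli stacks.
Thus theories valued in Chow groups or in orbifold $K$-theory are not covered.
A genuinely equivariant refinement would be needed for quantum $K$-theory.
\end{enumerate}

\subsection*{Guide to the paper}
Section~\ref{sec background} sets up modular operads and their algebras.
Theorems~\ref{intro nodes} and~\ref{intro prop} are proved in Sections~\ref{sec nodes} and~\ref{sec prop}.
Section~\ref{sec cospans} gives the universal property of labelled cospans.
We classify semisimple theories on smooth surfaces in Section~\ref{sec handle}, and their genus zero counterparts in Section~\ref{sec genus zero}.
Theorems~\ref{intro classification} and~\ref{intro reconstruction} are deduced in Section~\ref{sec main}.
Three general categorical facts are deferred to the appendix.

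\section{Modular operads and their algebras}\label{sec background}

\begin{convention}
Categories and operads are $\infty$-categories and $\infty$-operads \cite{HTT,HA}, and topological ones are regarded as such.
We write $\cC$ for a symmetric monoidal category, $h\cC$ for its homotopy category, and $\cV$ for a stable presentably symmetric monoidal category.
The symmetric monoidal envelope of an operad is denoted by $\Env$, and the homotopy type of a category or of a topological stack \cite{Noohi} by $|-|$.
The group $G$ is either trivial or the circle group $\TT$.
\end{convention}

The \mydef{upward Brauer category} $\sB_G$ is the following topological category, monoidal under disjoint union.
Its objects are finite sets.
A morphism $I \to J$ consists of an injection, a partition of the complement of its image into pairs, and a label in $G$ on each \emph{strand}, meaning each element of $I$ and each pair.
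Composition concatenates strands and multiplies labels.
The \emph{cup} $\varnothing \to \{1,2\}$ has stabilizer $G \rtimes C_2$, which is $O(1)$ or $O(2)$.
By Proposition~\ref{prop free}, a symmetric monoidal functor $\sB_G \to \cC$ is an object $V$ with a $G$-action and a $(G \rtimes C_2)$-invariant copairing $\theta \colon \one \to V \otimes V$.

\begin{definition}\label{def state}
Such a functor is a \mydef{state space} if $\theta$ is \emph{perfect}, that is, the coevaluation of a duality.
We write $\St_G(\cC)$ for the space of these.
Forgetting labels gives $\pi \colon \sB_\TT \to \sB_1$, and a \mydef{trivialization} of $V \in \St_\TT(\cC)$ is a point in the fiber of $\pi^* \colon \St_1(\cC) \to \St_\TT(\cC)$ over $V$.
\end{definition}

\begin{definition}
Let $\sO_G$ be the topological operad whose colors are the pairs $(g,I)$ with $g \geq 0$, $I$ a nonempty finite set, and $2g-2+|I|>0$.
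A morphism $I \to \coprod_{v \in S} I_v$ in $\sB_G$ determines a graph with vertices $S$, legs $I$, and an edge for each pair.
The operations from $(g_v,I_v)_{v \in S}$ to $(g,I)$ are those morphisms whose graph is connected, with first Betti number $g - \sum g_v$.
A \mydef{$G$-modular operad} is an $\sO_G$-algebra in spaces.
A \mydef{$G$-cyclic operad} is an algebra over the full suboperad of colors with $g=0$.
\end{definition}

For $G=1$ these are the homotopy coherent versions of the stable modular operads of \cite{GK}, with the arity zero part omitted.
We write $P_0$ for the cyclic operad underlying $P$.
Cyclic operads will be regarded as modular operads by operadic left Kan extension, which leaves the genus zero part unchanged.

\begin{definition}
There is a tautological map of operads $\lambda \colon \sO_G \to \sB_G^\op$.
For $V \in \St_G(\cC)$, the functor $I \mapsto \Map(V^{\otimes I},\one)$ on $\sB_G^\op$ is lax symmetric monoidal, and we let $\End_V$ be its restriction along $\lambda$.
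A \mydef{$P$-algebra} in $\cC$ is a state space $V$ with a map $P \to \End_V$.
The space of these is $\Alg_P(\cC)$.
\end{definition}

\begin{example}
The spaces $\dm(g,I) = |\Mbar_{g,I}|$ form a $1$-modular operad.
Homotopy CohFTs are the $\dm$-algebras, and genus zero theories are the $\dm_0$-algebras.
\end{example}

\begin{example}[\cite{KSV}]
Let $\Mtil_{g,I}$ be the moduli space of stable curves with a ray in the tangent line at each marked point, and a ray in the tensor product of the two tangent lines at each node.
It is a principal $\TT^I$-bundle over the real oriented blow-up of $\Mbar_{g,I}$ along its boundary divisor.
Gluing tensors the rays together, and labels rotate them.
This gives a $\TT$-modular operad $\sm(g,I) = |\Mtil_{g,I}|$ with a map $\sm \to \pi^*\dm$.
\end{example}

\begin{example}\label{ex bord}
Let $\bord$ be the oriented two-dimensional bordism category.
The circle, with its rotations and the bent cylinder, is a state space in $\bord$.
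We use the standard identification of $\sm(g,I)$ with the component of connected genus $g$ surfaces in $\End_{S^1}(g,I)$; see \cite{KSV} and \cite[Chapter 6]{BK}.
To recall it, model $\bord$ by topological surfaces, as one may in this dimension.
Blow up each special point of the normalization of a curve to a circle, and use the rays to glue the circles at the nodes and to parametrize the rest.
This gives surface bundles over the $\Mtil_{g,I}$ which are compatible with gluing, and they are universal by Teichm\"uller theory.
\end{example}

Suppose $V$ is an algebra over $\sm$, $\dm$, $\sm_0$, or $\dm_0$.
The genus zero spaces with three and four legs are connected.
So in $h\cC$ the object $V$ has a commutative and associative product $\mu$, and $\delta = (\mu \otimes \id)(\id \otimes \theta)$ is a bimodule map dual to $\mu$.

\begin{definition}
The algebra $V$ is \mydef{semisimple} if the \mydef{handle operator} $\mu\delta \colon V \to V$ is an equivalence.
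\end{definition}

In that case $(\mu\delta)^{-1}\mu\theta$ is a unit for $\mu$, and $\delta(\mu\delta)^{-1}$ is a bimodule section of $\mu$ in $h\cC$.
For complex vector spaces this recovers the usual notion.

\section{Smooth surfaces vs.\ stable curves}\label{sec nodes}

Fix a color $(g,I)$ and write $\Mbar = \Mbar_{g,I}$.
The slice $\sG = \Env(\sO_1)_{/(g,I)}$ is the category of stable graphs and edge contractions.
Let $\sG' \subset \sG$ be the full subcategory of graphs having an edge, and put $\Mbar_\Gamma = \prod_v \Mbar_{g_v,I_v}$.
For a representable map of topological stacks $Y \to \Mbar$, define
\[
  L(Y) = \colim_{\Gamma \in \sG'} |\Mbar_\Gamma \times_{\Mbar} Y|.
\]

\begin{lemma}\label{lem blowup}
Let $X = \Mtil_{g,I}/\TT^I$ be the real oriented blow-up.
The following square is a pushout of spaces.
\[ \begin{tikzcd}
L(X) \rar \dar & {|X|} \dar \\
L(\Mbar) \rar & {|\Mbar|}
\end{tikzcd} \]
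\end{lemma}
\begin{proof}
A curve with dual graph $\Gamma_0$ has arbitrarily small polydisk charts $W \to \Mbar$, with a coordinate $t_e$ for each edge $e$ of $\Gamma_0$, such that the node $e$ persists exactly where $t_e=0$.
Choose a hypercover of $\Mbar$ by disjoint unions of such charts.
Homotopy types take hypercovers to colimits \cite{DI}, so it is enough to prove the claim after pulling everything back to one chart $W$.

The components of $\Mbar_\Gamma \times_{\Mbar} W$ are indexed by the contractions $\Gamma_0 \to \Gamma$.
Each is the subspace of $W$ on which $t_e = 0$ for all uncontracted $e$.
The space $X_W = X \times_{\Mbar} W$ is obtained from $W$ by replacing each $t_e$-disk by $[0,1) \times \TT$, so it deformation retracts onto the preimage of any of these subspaces.
Hence for both $Y = \Mbar$ and $Y = X$ we have
\[
  |\Mbar_\Gamma \times_{\Mbar} Y_W| \simeq \sG(\Gamma_0,\Gamma) \times |Y_W|,
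\]
naturally in $\Gamma$.
If $\Gamma_0 \in \sG'$, then the corepresentable functor has contractible colimit, and both horizontal maps are equivalences.
Otherwise the left column is empty and $X_W = W$.
\end{proof}

\begin{theorem}\label{thm nodes}
For each $1$-modular operad $Q$, the map $\Map(\dm,Q) \to \Map(\sm,\pi^*Q)$ is an equivalence.
Consequently
\[
  \Alg_{\dm}(\cC) \simeq \Alg_{\sm}(\cC) \times_{\St_\TT(\cC)} \St_1(\cC).
\]
The same holds for $\dm_0$ and $\sm_0$.
\end{theorem}
\begin{proof}
Give the color $(g,I)$ the degree $3g-3+|I|$.
The degree of the output of an operation is the sum of the degrees of its inputs plus its number of edges, so Lemma~\ref{lem latching} applies to $\sO_1$ and $\sO_\TT$.
The latching object of $\dm$ at $(g,I)$ is $L(\Mbar)$.

To find that of $\sm$, note that in $\Env(\sO_\TT)_{/(g,I)}$ the morphisms over a given contraction $\Gamma \to \Gamma'$ form a torsor for $\TT^{E(\Gamma')}$, where $E$ denotes the set of edges.
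Thus the functor to $\sG$ is a left fibration with fibers $B\TT^{E(\Gamma)}$.
Here each circle acts by rotating the two halves of its edge in opposite directions.
The quotient of $\prod_v \Mtil_{g_v,I_v}$ by this action remembers only the tensor product of the two rays at each edge, so it is $\Mbar_\Gamma \times_{\Mbar} \Mtil_{g,I}$.
The latching object is therefore $L(\Mtil_{g,I})$, and the homotopy orbits of the latching map by $\TT^I$ are $L(X) \to |X|$.

On the groupoids of colors, $\pi^*$ is right adjoint to taking these orbits.
Now compare the pullback squares of Lemma~\ref{lem latching} for $\Map(\dm,Q)$ and $\Map(\sm,\pi^*Q)$.
By Lemma~\ref{lem blowup}, an equivalence in degrees $<d$ implies an equivalence in degrees $\leq d$.
The first claim follows on passing to the limit, and the second follows from $\pi^*\End_V = \End_{\pi^*V}$.
For the last, use only the colors with $g=0$.
\end{proof}

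\section{Modular operads vs.\ bordism categories}\label{sec prop}

Let $P$ be a $G$-modular operad.
Its operadic left Kan extension $\lambda_!P$ is a commutative algebra in presheaves on $\sB_G$ under Day convolution.

\begin{definition}
Let $\cob(P)$ be the full symmetric monoidal subcategory of $\lambda_!P$-modules on the free modules $\lambda_!P \otimes \sB_G(-,J)$.
We identify its objects with finite sets.
\end{definition}

A $P$-algebra structure on $V \colon \sB_G \to \cC$ is adjoint to a map of commutative algebras $V_!\lambda_!P \to \one$ in presheaves on $\cC$.
Base change along it extends $V$ to a symmetric monoidal functor $\cob(P) \to \cC$, naturally in $P$ and $\cC$.

The mapping spaces of $\cob(P)$ are the coends
\[
  \cob(P)(I,J) \simeq \int^{x \in \Env(\sO_G)} P(x) \times \sB_G(I, \lambda x \amalg J),
\]
where $P$ sends a list of colors to the product of its values.
A point of $\sB_G(I,\lambda x \amalg J)$ is a graph with vertices $x$, \emph{inputs} $I$, and \emph{outputs} $J$.
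It may be disconnected, and it may contain bare strands, each of which has at least one end in $J$.
Composition glues graphs.

\begin{definition}
Let $\cob_+(P) \subseteq \cob(P)$ be the wide symmetric monoidal subcategory given by the graphs in which every component has an output.
\end{definition}

Fix the partition of $I \amalg J$ into components, the set of bare components, and the genera of the others.
As a presheaf in $x$, the space of graphs of this type is a representable times one copy of $G$ for each bare strand.
Hence
\begin{equation}\label{eq homs}
  \cob_+(P)(I,J) \simeq \coprod_{I \to K \twoheadleftarrow J} \ \prod_{k \in K} P^+(I_k \amalg J_k).
\end{equation}
The coproduct is over isomorphism classes of cospans with surjective right leg, and $P^+(L)$ is $\coprod_g P(g,L)$ with an extra summand $G$ when $|L|=2$.

Let $\Gamma$ be a graph in which every component has an output.
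A \mydef{flow} on $\Gamma$ is a function $\varphi$ which selects a half-edge at each vertex, never one attached to an input.
Draw an arrow $v \to w$ when $\varphi(v)$ belongs to an edge whose other half is at $w$.
Let $K(\Gamma)$ be the simplicial set whose $n$-simplices are the tuples of flows $(\varphi_0,\dots,\varphi_n)$ whose arrows, taken together, contain no directed cycle.

\begin{lemma}\label{lem flows}
The simplicial set $K(\Gamma)$ is weakly contractible.
\end{lemma}
\begin{proof}
For a flow $\varphi$, let $U_\varphi$ be the set of real functions $f$ on the vertices with $f(v)<f(w)$ for each arrow $v \to w$.
These sets are open and convex, and $\bigcap_i U_{\varphi_i}$ is nonempty just when $(\varphi_0,\dots,\varphi_n)$ is a simplex.
By the nerve theorem, $K(\Gamma)$ is equivalent to $U = \bigcup_\varphi U_\varphi$.

A function lies in $U$ just when every vertex not attached to an output has a neighbor with a larger value.
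An example is $f_0$, minus the distance to the set of vertices attached to outputs.
The set $U$ is closed under adding constants and under pointwise maximum.
On a compact subset of $U$, the map $f \mapsto \max(f,f_0+t)$ is the inclusion for $t \ll 0$ and is constant for $t \gg 0$.
Thus $U$ is weakly contractible.
\end{proof}

\begin{theorem}\label{thm prop}
For each $V \in \St_G(\cC)$, the map
\[
  \Map(P,\End_V) \longrightarrow \Map^{\otimes}_{\sB_G/}(\cob_+(P),\cC)
\]
to the space of symmetric monoidal extensions of $V$ is an equivalence.
\end{theorem}
\begin{proof}
Sifted colimits of modular operads are computed colorwise.
By \eqref{eq homs} and Lemma~\ref{lem sifted}, both sides take sifted colimits in $P$ to limits.
So we may assume that $P$ is free on a set of elements $x_a \in P(g_a,L_a)$.
Then $\cob_+(P)(I,J)$ has one component $G^{\textup{strands}(\Gamma)}$ for each isomorphism class of graphs $\Gamma$ assembled from the $x_a$ in which every component has an output.
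(Such a graph has no automorphisms, since its half-edges are named and each component has a named leg.)

Let $P^{(n)}$ be free on elements $x_{a,\ell}$ of color $(g_a,L_a)$, one for each $a$ and each $\ell = (\ell_0,\dots,\ell_n) \in L_a^{n+1}$.
As $L_a$ is nonempty, this is a simplicial modular operad with colimit $P$.
Call $\ell_0,\dots,\ell_n$ the \emph{outgoing} half-edges of $x_{a,\ell}$, and write $S_\ell \subseteq L_a$ for the set of them.
A graph assembled from the $x_{a,\ell}$ is \emph{admissible} if no outgoing half-edge is attached to an input, and the arrows determined by the outgoing half-edges contain no directed cycle.
Following arrows shows that each of its components has an output.

When two admissible graphs are composed, the new arrows all run from the first graph to the second.
So the admissible graphs form a symmetric monoidal subcategory $\cF_n \subseteq \cob_+(P^{(n)})$ containing $\sB_G$.
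The simplicial operators preserve these subcategories.
The part of $\cF_\bullet(I,J)$ over the component of $\Gamma$ in $\cob_+(P)(I,J)$ is $G^{\textup{strands}(\Gamma)} \times K(\Gamma)$.
Lemmas~\ref{lem flows} and~\ref{lem sifted} therefore give $\colim_n \cF_n \simeq \cob_+(P)$.

Next we observe that $\cF_n$ is free over $\sB_G$ on the morphisms $L_a \setminus S_\ell \to S_\ell$ obtained by attaching cups to the outgoing half-edges of $x_{a,\ell}$.
Indeed, by Proposition~\ref{prop free} the morphisms of the free category are the acyclic directed graphs built from these generators and from cups.
Erasing the cups gives an admissible graph.
Conversely, each strand of an admissible graph has at most one end which is an input or an outgoing half-edge, and a cup must be inserted on exactly those strands which have none.
On both sides each strand contributes one factor of $G$, so the mapping spaces agree.

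It follows that the map in the statement is the limit over $n$ of products of the maps
\[
  \Map(V^{\otimes L_a},\one) \longrightarrow \Map(V^{\otimes (L_a \setminus S_\ell)}, V^{\otimes S_\ell})
\]
given by attaching copies of $\theta$.
These are equivalences because $\theta$ is perfect.
\end{proof}

\section{Separable algebras and labelled cospans}\label{sec cospans}

\subsection{Separable algebras}
An idempotent $e \in \pi_0\Map(\one,B)$ splits a commutative algebra in $\cV$ as $B \simeq eB \times (1-e)B$.
The \emph{projection} $B \to eB$ is the universal map sending $e$ to $1$, hence an epimorphism of commutative algebras.
The \emph{inclusion} $eB \to B$ is a map of nonunital algebras.

A commutative algebra $A$ is \mydef{separable} if $\mu \colon A \otimes A \to A$ is a projection.
We write $e_A$ for the idempotent and $\Delta$ for the inclusion.
It is equivalent to ask that $\mu$ have a bimodule section in $h\cV$: such a section sends $1$ to an idempotent, and is then the corresponding inclusion.
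We call $A$ \mydef{finite \'etale} if it is also dualizable.
The following facts are standard (see \cite{Ramzi}).

\begin{lemma}\label{lem separable}
Let $A$ be a separable commutative algebra in $\cV$.
\begin{enumerate}[left=0pt]
\item The space of commutative algebra maps $A \to B$ is discrete for every $B$.
The functor $I \mapsto A^{\otimes I}$ preserves pushouts of finite sets and takes surjections to projections.
\item Separable algebras and nonunital maps form an ordinary symmetric monoidal category $\cY$, and $\cY \to h\cV$ is faithful.
\item If $A$ is dualizable, then $e_A$ is perfect, and it identifies the dual of $\Delta$ with $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\mu$ is an epimorphism, the diagonal of $\Map(A,B)$ is a monomorphism.
Together with $\Map(A^{\otimes I},B) = \Map(A,B)^I$, this gives (1).
A nonunital map $A \to B$ is a unital map out of the unitalization $A^+ \simeq \one \times A$, that is, an idempotent $e$ and a unital map $A \to eB$.
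Two unital maps $f,f'$ agree just when $\mu(f \otimes f')e_A = 1$, which holds if they agree in $h\cV$.
This gives (2).

For (3), let $\tr \colon A \to \one$ be the trace of multiplication.
Then $(\tr \otimes \id)e_A$ is the $A$-linear trace of $e_A$ acting on $A \otimes A$.
This is a projection onto a free summand of rank one, so the trace is $1$.
As $\Delta$ is a bimodule map, it follows that $\tr \circ \mu$ is an evaluation for $e_A$, and that $\Delta$ is dual to $\mu$.
\end{proof}

\subsection{Labelled cospans}
Let $\Pi$ be a connected infinite loop space, regarded as a symmetric monoidal groupoid with unit $0$, and put $\cE = \Env(\Pi)$.
This is the left fibration over finite sets with fibers $\Pi^I$, so it has pushouts, which are created in finite sets.

\begin{definition}
Let $\csp(\Pi)$ be the symmetric monoidal category of cospans in $\cE$.
Let $\csp_+(\Pi)$ be the wide subcategory of cospans $x \to k \leftarrow y$ whose right leg is surjective on underlying sets.
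\end{definition}

The space of morphisms $(I,p) \to (J,q)$ over a cospan of sets $I \to K \leftarrow J$ is
\begin{equation}\label{eq cospans}
  \prod_{k \in K} \Map_\Pi\Big(\sum_{i \in I_k} p_i, \sum_{j \in J_k} q_j\Big).
\end{equation}
In the rest of this section we write $\cD = \csp_+(\Pi)$.
It contains $\cE$ as a wide subcategory.
A surjection $r \colon y \to k$ in $\cE$ gives a reversed cospan $r^\dagger \colon k \to y$ with $rr^\dagger \simeq \id$.
Composition with the $r^\dagger$ is an equivalence
\begin{equation}\label{eq decomposition}
  \coprod_{r \colon y \twoheadrightarrow k} \cE(x,k) \simeq \cD(x,y),
\end{equation}
where $r$ runs over the partitions of the underlying set of $y$.

A symmetric monoidal functor $F \colon \cE \to \cV$ is a lax symmetric monoidal functor on $\Pi$.
The latter lifts uniquely to a unit-preserving lax symmetric monoidal functor $\Pi \to \Mod_A(\cV)$, where $A = F(0)$.
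The lift is strong monoidal, as every object of $\Pi$ is equivalent to $0$.
So $F$ amounts to a commutative algebra $A$ and an infinite loop map $\phi \colon \Pi \to BGL_1A$.
We say that $F$ is \emph{separable} if $A$ is.

Let $\cX$ be the category of pairs $(B,N)$, where $B$ is a separable algebra and $N$ is a $B$-module, with nonunital maps.
This is a full subcategory of the algebras over a two-colored operad, and we give it the pointwise tensor product.
The maps $(B',N') \to (B,N)$ over a given $g \colon B' \to B$ in $\cY$ are the $(B')^+$-linear maps $N' \to N$.
Since $(B')^+ \simeq \one \times B'$, they form the space
\begin{equation}\label{eq module maps}
  \Map_{B'}(N', g(1)N).
\end{equation}
The category of pairs of a commutative algebra and a module in $\Pi$ is $\Pi$ itself.
Applying a separable $F$ to such pairs gives a natural symmetric monoidal lift $\tilde F \colon \cE \to \cX$, with $\tilde F(I,p) = (A^{\otimes I}, F(I,p))$.

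\begin{proposition}\label{prop extension}
Let $F$ be separable.
Consider the symmetric monoidal extensions $\cD \to \cX$ of $\tilde F$ which, on underlying algebras, send each $r^\dagger$ to the inclusion belonging to the projection $A^{\otimes r}$.
The space of these is contractible.
\end{proposition}
\begin{proof}
Since $\cY$ is an ordinary category, there is at most one candidate $a \colon \cD \to \cY$ for the functor of underlying algebras.
It sends a morphism over $I \to K \twoheadleftarrow J$ to the composite of $A^{\otimes I} \to A^{\otimes K}$ and the inclusion into $A^{\otimes J}$.
By Lemma~\ref{lem separable}(1), the idempotent belonging to a pushout of a surjection is the image of the original idempotent.
Hence $a$ respects composition and tensor products in $h\cV$, and so in $\cY$.

Now pass to the total categories over pointed finite sets.
We claim that $\tilde F$ has a right Kan extension along $\cE^\otimes \to \cD^\otimes$, relative to $\cX^\otimes \to \cY^\otimes$ and lying over $a$, whose counit is an equivalence.
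Fix $x \in \cD^\otimes$, and let $\cK$ be the category of pairs $(y,f)$ with $y \in \cE^\otimes$ and $f \colon x \to y$ in $\cD^\otimes$.
Fix also $m \in \cX^\otimes$ and a map $g$ from its image in $\cY^\otimes$ to $a(x)$.
Let $T(y,f)$ be the space of maps $m \to \tilde F(y)$ over $a(f)g$.
We must show that $\lim_{\cK} T \to T(x,\id)$ is an equivalence.

Write $f = r^\dagger f'$, with $f'$ in $\cE^\otimes$ and $r \colon y \to k$ a tuple of surjections.
For $t \colon y \to z$ in $\cE^\otimes$, the composite $tf$ lies in $\cE^\otimes$ just when $t$ factors through the epimorphism $r$.
Therefore the full subcategory $\cE^\otimes_{x/} \subseteq \cK$ is reflective, with units $r \colon (y,f) \to (k,f')$.
On modules, $\tilde F(r)$ is the projection onto the summand cut out by the idempotent of $r$, and $a(f)g$ takes values in the corresponding factor of $a(y)$.
By \eqref{eq module maps}, the functor $T$ inverts the units, so it factors through the reflector.
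A left adjoint is an initial functor, so $\lim_\cK T$ is the limit over $\cE^\otimes_{x/}$, which is $T(x,\id)$.

This proves the claim, and also shows that every extension of $\tilde F$ over $a$ is a relative right Kan extension.
These form a contractible space, by \cite[4.3.2.15]{HTT} applied to the mapping cylinder.
They are symmetric monoidal, since all cocartesian morphisms of $\cD^\otimes$ come from $\cE^\otimes$.
\end{proof}

\begin{theorem}\label{thm cospans}
Restriction to $\cE$ identifies the space of symmetric monoidal functors $\csp_+(\Pi) \to \cV$ with the space of pairs $(A,\phi)$, where $A$ is separable and $\phi \colon \Pi \to BGL_1A$ is an infinite loop map.
\end{theorem}
\begin{proof}
Let $Z \colon \cD \to \cV$ be symmetric monoidal, with algebra $A$.
For the surjection $r$ from two points to one, all labelled by $0$, composing cospans shows that $Z(r^\dagger)$ is a bimodule section of $\mu$ in $h\cV$.
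So $A$ is separable and $Z(r^\dagger) \simeq \Delta$.
Up to equivalence, this $r$ generates all surjections under tensor product and composition.
Thus $Z|_\cE$ determines the homotopy class of every $Z(r^\dagger)$.

Write $\rho$ for the restriction map to separable functors.
Proposition~\ref{prop extension}, followed by $(B,N) \mapsto N$, gives a section $\varepsilon$ of $\rho$.
It is natural for colimit-preserving symmetric monoidal functors of $\cV$, since these preserve the condition in that proposition.
It remains to show that $\varepsilon\rho$ is an equivalence.

As a functor of $\cV$, the domain of $\rho$ is corepresented by the spectral presheaves $\cV_0 = \Fun(\cD^\op,\mathsf{Sp})$.
So $\varepsilon\rho$ is induced by a colimit-preserving symmetric monoidal endofunctor $\Phi$ of $\cV_0$.
As $\rho\varepsilon\rho \simeq \rho$, this is a functor under $\cE$, and by the first paragraph it fixes each $r^\dagger$ up to homotopy.
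The objects of $\cD$ are compact generators of $\cV_0$, with mapping spectra $\Sigma^\infty_+\cD(x,y)$.
By \eqref{eq decomposition}, $\Phi$ acts on each of these by a map homotopic to the identity.
Hence $\Phi$ is an equivalence.
\end{proof}

\section{Inverting the handle}\label{sec handle}

We first explain how to produce algebras from Theorem~\ref{thm cospans}.
Summing labels gives a symmetric monoidal functor $\csp(\Pi) \to \Pi$.
Call a cospan \emph{connected} if its middle set is a point.
By \eqref{eq cospans}, summing identifies the connected cospans between two objects with the corresponding mapping space in $\Pi$.
So a state space $V$ in $\Pi$ lifts uniquely to a one-point state space $\tilde V$ in $\csp(\Pi)$ with connected copairing.
The connected cospans form a modular suboperad of $\End_{\tilde V}$, which maps to $\End_V$ by an equivalence.
Hence any $Z \in \Alg_P(\Pi)$ lifts uniquely to an algebra made of connected cospans, and determines a symmetric monoidal functor
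\[
  u_Z \colon \cob_+(P) \longrightarrow \csp_+(\Pi).
\]

\begin{definition}\label{def transfer}
Let $A$ be finite \'etale and $\phi \colon \Pi \to BGL_1A$ an infinite loop map.
Compose $u_Z$ with the functor which corresponds to $(A,\phi)$ in Theorem~\ref{thm cospans}.
Up to equivalence the resulting copairing is $\Delta$ applied to a unit, so it is perfect by Lemma~\ref{lem separable}.
Theorem~\ref{thm prop} gives a $P$-algebra $Z_{A,\phi}$ in $\cV$, which we call the \mydef{transfer} of $Z$.
\end{definition}

Transfer is natural in $P$ and in $\Pi$; in particular $Z_{A,\phi} \simeq (\phi_*Z)_{A,\id}$.
We apply it to $\Pi = |\bord|$, using the following known result.

\begin{theorem}[\cite{Harer,MW,GMTW,Nguyen}]\label{thm MW}
The space $|\bord|$ is connected, and $\Omega|\bord| \simeq \Omega^\infty MTSO(2)$ as infinite loop spaces.
Half the Euler characteristic identifies its group of components with $\mathbb{Z}$.
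Fix closed one-manifolds $N$ and $N'$, with $N'$ nonempty.
The space of connected genus $g$ bordisms from $N$ to $N'$ maps to a component of the space of paths from $N$ to $N'$ in $|\bord|$.
This map is an integral homology isomorphism in a range of degrees which tends to infinity with $g$.
\end{theorem}

Thus infinite loop maps $|\bord| \to BGL_1A$ are the same as maps of spectra $\mt{2} \to gl_1A$.
Let $Z^{\textup{taut}}$ be the image in $|\bord|$ of the $\sm$-algebra of Example~\ref{ex bord}.
Write $u$ for $u_{Z^{\textup{taut}}}$, and $h$ for the genus one surface with one input and one output.
An $\sm$-algebra sends $h$ to its handle operator.

\begin{proposition}\label{prop localization}
Restriction along $u$ identifies symmetric monoidal functors $\csp_+(|\bord|) \to \cV$ with the symmetric monoidal functors $\cob_+(\sm) \to \cV$ which invert $h$.
\end{proposition}
\begin{proof}
Write $\cD = \csp_+(|\bord|)$.
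The functor $u$ is essentially surjective and inverts $h$.
For each finite set $J$, postcomposition with $h^{\otimes J}$ therefore gives a map of presheaves
\begin{equation}\label{eq telescope}
  \colim \big( \cob_+(\sm)(-,J) \to \cob_+(\sm)(-,J) \to \cdots \big) \longrightarrow \cD(u(-),uJ).
\end{equation}
By \eqref{eq homs} and \eqref{eq cospans}, its value at $I$ is a coproduct over cospans $I \to K \twoheadleftarrow J$ of products over $K$.
Every component has an output, so its genus increases at each step of the telescope.
By Theorem~\ref{thm MW}, each factor is a homology equivalence.
Hence \eqref{eq telescope} becomes an equivalence after applying $\Sigma^\infty_+$.

Let $Z \colon \cob_+(\sm) \to \cV$ be a symmetric monoidal functor which inverts $h$.
The left Kan extension $(u_!Z)(uJ)$ is the colimit of $Z$ weighted by $\cD(u(-),uJ)$.
As $\cV$ is stable, we may replace this weight by the domain of \eqref{eq telescope}.
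We obtain the telescope of $Z(J)$ along the equivalence $Z(h)^{\otimes J}$.
Thus the unit $Z \to u^*u_!Z$ is an equivalence.

The functor $u_!$ is symmetric monoidal for Day convolution, so $u_! \dashv u^*$ lifts to lax symmetric monoidal functors.
Since $u$ is essentially surjective, $u^*$ is conservative and detects strong monoidality.
So the adjunction restricts to the two categories in the statement, where its unit, and hence also its counit, is an equivalence.
\end{proof}

\begin{theorem}\label{thm smooth}
The map $(A,\phi) \mapsto Z^{\textup{taut}}_{A,\phi}$ is an equivalence from the space of finite \'etale algebras $A$ with a map $\phi \colon \mt{2} \to gl_1A$ to the space of semisimple $\sm$-algebras in $\cV$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm prop}, Proposition~\ref{prop localization}, and Theorem~\ref{thm cospans}, semisimple $\sm$-algebras correspond to the pairs $(A,\phi)$ for which $A$ is separable and the copairing is perfect.
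By Lemma~\ref{lem separable}(3), the copairing is perfect just when $A$ is dualizable.
\end{proof}

\section{Semisimple cyclic algebras}\label{sec genus zero}

Let $P$ be a $G$-cyclic operad.
Let $\sF_P \subseteq \cob_+(P)$ be the wide subcategory of morphisms whose components have genus zero and exactly one input; its opposite is the envelope of the operad underlying $P$.
Let $N_P(J) \subseteq \cob_+(P)(\varnothing,J)$ be the space of connected morphisms of genus zero.
This is a functor of $J \in \sF_P$.

\begin{lemma}\label{lem modules}
Restriction identifies $P$-algebras in $\cC$ with pairs $(C,m)$, where $C \colon \sF_P \to \cC$ is a symmetric monoidal functor and $m \colon N_P \to \Map(\one,C(-))$ is a natural transformation taking the cup to a perfect copairing.
\end{lemma}
\begin{proof}
When $P$ is empty, such a pair is just a state space.
So we may work over a fixed state space $V$.
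To give $m$ is to extend $C$ over the category obtained from $\sF_P$ by adjoining an object $\bot$ with $\Map(\bot,J) = N_P(J)$, in such a way that $\bot \mapsto \one$.
By Lemma~\ref{lem sifted}, both sides take sifted colimits in $P$ to limits, and we may assume that $P$ is free on elements $x_a \in P(0,L_a)$.

By Proposition~\ref{prop free}, the category $\sF_P$ is then free on a $G$-object and on morphisms $\{\ell\} \to L_a \setminus \{\ell\}$, one for each $a$ and each $\ell \in L_a$.
The points of $N_P$ are trees.
Let $N^{\textup{v}}$, $N^{\textup{s}}$, and $N^{\textup{h}}$ be the functors of trees with a chosen vertex, strand, and half-edge, respectively.
The incidence graph of the vertices and strands of a tree is contractible, so $N_P$ is the pushout of $N^{\textup{v}} \leftarrow N^{\textup{h}} \to N^{\textup{s}}$.
Directing a tree away from the chosen part shows that
\[
  N^{\textup{v}} \simeq \coprod_a \sF_P(L_a,-), \qquad
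  N^{\textup{h}} \simeq \coprod_{a,\ell} \sF_P(L_a,-), \qquad
  N^{\textup{s}} \simeq \sF_P(\{1,2\},-)_{h(G \rtimes C_2)}.
\]
Hence a pair $(C,m)$ over $V$ consists of maps $m_a \colon \one \to V^{\otimes L_a}$, maps $c_{a,\ell} \colon V \to V^{\otimes (L_a \setminus \{\ell\})}$, and homotopies $(c_{a,\ell} \otimes \id)\theta \simeq m_a$.
Since $\theta$ is perfect, the last two items form a contractible space of choices, and the $m_a$ amount to a map $P \to \End_V$.
\end{proof}

Now take $P = \sm_0$ and drop the subscripts.
We use the usual description of genus zero surfaces as complements of disks, which comes from Smale's theorem and isotopy extension (see \cite{Giansiracusa}).
It identifies $\sF^\op$ with the envelope of the nonunital framed $E_2$-operad.
Capping off with disks gives a map
\[
  p \colon N \longrightarrow B\mathrm{Diff}^+(S^2) \simeq BSO(3)
\]
to a constant functor.
For $|J| \geq 2$ its fiber at $J$ is the space of oriented embeddings of $J$ disks in $S^2$, and otherwise $N(J)$ is empty.

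\begin{lemma}\label{lem sphere}
Let $B$ be a separable commutative algebra in $\cV$.
Then $p$ and the multiplication of $B$ induce an equivalence
\[
  \int^{J \in \sF} N(J) \otimes B^{\otimes J} \longrightarrow \Sigma^\infty_+BSO(3) \otimes B.
\]
\end{lemma}
\begin{proof}
Let $\mathcal{U}_r$ be the category of embeddings of at least $r$ disks in $S^2$, with those morphisms which are surjective on components.
Our map is the colimit over $BSO(3)$ of the map $\colim_{U \in \mathcal{U}_2} B^{\otimes \pi_0U} \to B$.
Since $S^2$ is connected, the colimit over $\mathcal{U}_1$ is the factorization homology of $B$ over $S^2$ \cite[\S5.5.4]{HA}.
This is the tensor of $B$ with $S^2$ in commutative algebras \cite[5.5.3.8]{HA}, which is $B$ by Lemma~\ref{lem separable}(1).

It remains to see that the diagram on $\mathcal{U}_1$ is left Kan extended from $\mathcal{U}_2$.
At a single disk, the cofiber of the comparison map is the object $Q$ of derived indecomposables of the nonunital $E_2$-algebra $B$.
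The twofold bar construction of the augmented algebra $B^+$ is $\one \oplus \Sigma^2Q$ \cite{Francis}.
But $B^+ \simeq \one \times B$, so the first bar construction is already $\one$.
Thus $Q \simeq 0$.
\end{proof}

Given a connected infinite loop space $\Pi$ and a map $\sigma \colon BSO(3) \to \Omega\Pi$, let $Z^\sigma$ be the $\sm_0$-algebra in $\Pi$ for which $C$ is constant at the unit and $m = \sigma p$.

\begin{theorem}\label{thm genus zero}
The map $(A,\sigma) \mapsto Z^\sigma_{A,\id}$ is an equivalence from the space of finite \'etale algebras $A$ with a map $\sigma \colon BSO(3) \to GL_1A$ to the space of semisimple $\sm_0$-algebras in $\cV$.
The state space of $Z^\sigma_{A,\id}$ is $A_\sigma$.
The genus zero part of $Z^{\textup{taut}}_{A,\phi}$ is naturally equivalent to $Z^{\phi s}_{A,\id}$.
\end{theorem}
\begin{proof}
The lift of $Z^\sigma$ to connected cospans is given by the functor $\sF \to \csp_+(\ast) \to \csp_+(\Pi)$ and by the cospans $\varnothing \to \ast \leftarrow J$ labelled by $\sigma p$.
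So $Z^\sigma_{A,\id}$ corresponds to the pair in which $C$ is the cocommutative coalgebra $(A,\Delta)$ and $m$ is the composite
\[
  N(J) \xrightarrow{\ p\ } BSO(3) \xrightarrow{\ \sigma\ } \Map(\one,A) \xrightarrow{\ \Delta\ } \Map(\one,A^{\otimes J}).
\]
On the stabilizer of the cup, $p$ is induced by $O(2) \subset SO(3)$.
Hence the state space is $A_\sigma$.
The handle operator is multiplication by a unit, so the algebra is semisimple.

Let $\cK$ be the space of symmetric monoidal functors $C \colon \sF \to \cV$ with dualizable values whose dual nonunital framed $E_2$-algebra is unital and separable in $h\cV$.
Each semisimple $\sm_0$-algebra gives a point of $\cK$, as noted at the end of Section~\ref{sec background}.
We use two known facts.
A unit in the homotopy category extends uniquely to a coherent unit \cite[5.4.4.5]{HA}.
A separable commutative algebra in $h\cV$ has a contractible space of $E_d$-refinements for each $2 \leq d \leq \infty$ \cite{Ramzi}.
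Together they identify $\cK$ with the fixed points of the trivial $SO(2)$-action on the groupoid of finite \'etale algebras in $h\cV$.
As $BSO(2)$ is simply connected, this is that groupoid itself.
By Lemma~\ref{lem separable}(3) and the case $d = \infty$, the map $A \mapsto (A,\Delta)$ is an equivalence from finite \'etale algebras in $\cV$ to $\cK$.

We next compare the fibers over $C = (A,\Delta)$.
The dual of $C$ is a nonunital commutative algebra which is isomorphic to $A$ in $h\cV$.
It therefore underlies a separable commutative algebra $B$, namely the factor of its unitalization cut out by its homotopy unit.
Mapping the equivalence of Lemma~\ref{lem sphere} into $\one$ shows that $\sigma \mapsto \Delta\sigma p$ is an equivalence from $\Map(BSO(3),\Map(\one,A))$ to the space of all transformations $m$.
The copairing is perfect just when $\sigma$ lands in the units.
With Lemma~\ref{lem modules}, this proves the first statement.

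Finally, the circle is a counital framed $E_2$-coalgebra in $\bord$.
Its counit, the disk, defines a monoidal transformation from $\sF \to \bord$ to the constant functor.
This becomes an equivalence in $|\bord|$, and it carries $m$ to the composite of $p$ with $B\mathrm{Diff}^+(S^2) \to \Omega|\bord|$.
The latter map is adjoint to $s$.
So the genus zero part of $Z^{\textup{taut}}$ is $Z^s$, and the last statement follows from the naturality of transfer.
\end{proof}

\section{Classification and reconstruction}\label{sec main}

\begin{proof}[Proof of Theorem~\ref{intro classification}]
By Theorem~\ref{thm nodes}, a homotopy CohFT is an $\sm$-algebra with a trivialization of its state space, and the two have the same handle operator.
Theorem~\ref{thm smooth} identifies the semisimple $\sm$-algebras with the pairs $(A,\phi)$.
Theorem~\ref{thm genus zero} identifies the state space with $A_{\phi s}$.
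\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro reconstruction}]
The first two claims follow in the same way from Theorems~\ref{thm nodes} and~\ref{thm genus zero}.
Semisimplicity depends only on genus zero, so the extensions of $(A,\sigma,R)$ are the extensions of $\sigma$ along $s$.
There is a cofiber sequence
\[
  MTSO(3) \longrightarrow \Sigma^\infty_+BSO(3) \longrightarrow MTSO(2)
\]
whose second map is the Pontryagin--Thom collapse of the universal sphere bundle \cite[\S3]{GMTW}.
That map is surjective on $\pi_0$, as the sphere has Euler characteristic two.
So the connective covers again form a cofiber sequence, whose second map is $s$.
Mapping it into $gl_1A$ gives the result.
\end{proof}

\begin{example}\label{ex rational}
Let $\Lambda = \mathbb{C}[t^{\pm 1}]$ with $t$ of degree two, let $\cV = \Mod_\Lambda$, and let $A = \Lambda^r$.
In positive degrees, the rational cohomology of $MTSO(2)$ has a basis of classes $\kappa_j$ of degree $2j$.
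So the homotopy class of $\phi$ consists of a nonzero scalar and a series $\sum_{j \geq 1} a_j\kappa_j$ for each factor of $A$.
Trivializations form a torsor for the automorphisms of the state space which become the identity when the circle is forgotten.
Writing $H^*(B\TT;\mathbb{C}) = \mathbb{C}[z]$, the group of components of these is Givental's group
\[
  \{ R(z) \in 1 + z\End(\mathbb{C}^r)[[z]] \mid R^*(-z)R(z) = 1 \}.
\]

More generally, suppose the homotopy groups of $A$ are rational and even.
The spectrum $\mt{3}$ has $\pi_0 = 0$, and its rational homology is one-dimensional in the degrees $4j-3$ for $j \geq 1$ and zero otherwise.
So the anomaly vanishes, and the classes of extensions form a torsor for $\prod_{j \geq 1} \pi_{4j-2}A$.
These are the degrees of the odd Chern characters of the Hodge bundle.
\end{example}

\begin{example}\label{ex anomaly}
Let $A$ be the sphere spectrum or $KO$, let $\cV = \Mod_A$, and let $\sigma$ be constant at $-1$.
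Then $A_\sigma$ is pulled back from $\St_1(\cV)$, so we have a semisimple genus zero theory.
It has no extension to a homotopy CohFT.
Indeed, an extension would give a map $\phi$ sending the class of the sphere to $[-1] \in \pi_0gl_1A$.
Since $\pi_1MTSO(2) = 0$, the Hopf map $\eta$ would annihilate $[-1]$.
But the $J$-homomorphism $O \to GL_1A$ is an infinite loop map which is bijective on $\pi_0$ and $\pi_1$, and $\eta$ acts nontrivially on $\pi_0O$.
\end{example}

\appendix

\section{Colimits of categories and operadic algebras}\label{appendix}

\begin{lemma}\label{lem sifted}
Let $\cC_i$ be a sifted diagram of categories with compatible essentially surjective functors from a fixed set $X$.
For $x,y \in X$, the mapping space from $x$ to $y$ in $\colim_i \cC_i$ is $\colim_i \cC_i(x,y)$.
The same holds for symmetric monoidal categories, and for those under a fixed one.
\end{lemma}
\begin{proof}
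Present $\cC_i$ by a Segal space with $X$ in degree zero.
Sifted colimits of spaces commute with finite products, so the levelwise colimit is a Segal space, and completion does not change its mapping spaces.
The forgetful functors in the last sentence preserve sifted colimits.
\end{proof}

\subsection{Latching objects}
Let $\sO$ be an operad whose colors have degrees in $\mathbb{N}$, with equivalent colors having equal degrees.
Suppose that each operation which is not an equivalence has all of its inputs in smaller degree than its output.
For an algebra $P$ in spaces, let $P[d]$ be its restriction to the groupoid of colors of degree $d$.
Let $P'$ be the operadic left Kan extension of the restriction of $P$ to degrees $<d$.
The \mydef{latching object} is $L_dP = P'[d]$.
Its value at $c$ is the colimit of $P$ over the non-invertible maps $x \to c$ in $\Env(\sO)$.

\begin{lemma}\label{lem latching}
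Write $\Map_{\leq d}$ for maps of algebras over the full suboperad $\sO_{\leq d}$ of colors of degree at most $d$.
Then $\Map(P,Q) \simeq \lim_d \Map_{\leq d}(P,Q)$, and
\[
  \Map_{\leq d}(P,Q) \simeq \Map_{\leq d-1}(P,Q) \times_{\Map(L_dP,Q[d])} \Map(P[d],Q[d]).
\]
\end{lemma}
\begin{proof}
The first claim holds because $\sO$ is the colimit of the $\sO_{\leq d}$.
For the second, work with $\sO_{\leq d}$-algebras and let $\mathrm{Fr}$ be left adjoint to $P \mapsto P[d]$.
A color of degree $d$ is an input only of equivalences.
So taking the coproduct with $\mathrm{Fr}(X)$ adds a disjoint copy of $X$ in degree $d$ and changes nothing else; this is clear for free algebras, and follows in general by sifted colimits.
Computing pushouts by the bar construction, we find that $P$ is the pushout of $P' \leftarrow \mathrm{Fr}(L_dP) \to \mathrm{Fr}(P[d])$.
Now map into $Q$.
\end{proof}

\subsection{Free symmetric monoidal categories}
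The next result belongs to the theory of $\infty$-properads \cite{BS}; we give a direct proof.
Write $\FF$ for the free commutative monoid functor.
Let $X$ be a space of generating objects and $Y \to \FF(X) \times \FF(X)$ a space of generating morphisms.
A \mydef{labelled graph} is a finite directed graph, with loose ends allowed and with no directed cycles, together with a point of $X$ for each edge and a compatible point of $Y$ for each vertex.
Spaces of labelled graphs are always homotopy quotients by graph isomorphisms.

\begin{proposition}\label{prop free}
In the symmetric monoidal category freely generated by $X$ and $Y$, the mapping spaces are the spaces of labelled graphs with prescribed inputs and outputs, and composition is grafting.
\end{proposition}
\begin{proof}
A \emph{cut} of $\Gamma$ is a set of vertices closed under predecessors, and $J(\Gamma)$ is the poset of cuts.
Let $D_n$ be the space of labelled graphs with a chain of cuts $S_0 \subseteq \dots \subseteq S_n$, where $S_0$ is empty and $S_n$ contains every vertex.
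Slicing along cuts makes $D$ a Segal space with the stated mapping spaces.
It is a commutative monoid under disjoint union, and $D_n$ is free on its connected graphs.

Let $D^m \subseteq D$ consist of the graphs whose components have at most $m$ vertices, so $D^0 = \FF(X)$.
Let $\partial_\Gamma$ be the simplicial subset of the nerve of $J(\Gamma)$ consisting of chains which omit the least or the greatest element.
In each simplicial degree, and hence as a simplicial commutative monoid, $D^m$ is obtained from $D^{m-1}$ by a pushout along
\[
  \FF\big(\colim_\Gamma \partial_\Gamma\big) \longrightarrow \FF\big(\colim_\Gamma J(\Gamma)\big),
\]
where $\Gamma$ runs over the space of connected labelled graphs with $m$ vertices.
The functor from simplicial spaces to categories preserves colimits and finite products, so it preserves $\FF$ and these pushouts.
For $m=1$ we have freely adjoined $Y$.

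For $m \geq 2$ it suffices to show that $\partial_\Gamma \to J(\Gamma)$ is a categorical equivalence.
Let $\bar J$ be the poset of nonempty proper cuts, and let $S_{\min}$ be the set of vertices without predecessors.
As $\Gamma$ is connected, $S_{\min}$ lies in $\bar J$, and the zigzag $S \supseteq S \cap S_{\min} \subseteq S_{\min}$ contracts $\bar J$.
So $\bar J \to \bar J^{\triangleright}$ is left anodyne.
By \cite[2.1.2.3]{HTT}, the inclusion of $\partial_\Gamma = \bar J^{\triangleleft} \amalg_{\bar J} \bar J^{\triangleright}$ into $J(\Gamma)$ is inner anodyne.
\end{proof}

\end{document}
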